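\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Iep}{\mathcal{I}_\ep}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\parag}[1]{\paragraph{\textmd{\textit{#1}}}}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{open}[thm]{Open problem}
\newtheorem{thmbibl}{Theorem}
\renewcommand{\thethmbibl}{\Alph{thmbibl}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{On the non-convergence of De Giorgi's elliptic regularization for supercritical wave equations}
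\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
De Giorgi proposed to obtain a solution of the wave equation $u_{tt}-\Delta u+|u|^{p-1}u=0$ as the limit of the minimizers of a family of strictly convex functionals. Serra and Tilli proved convergence up to subsequences for finite energy data. We show that subsequences cannot be avoided: for every $p>5$, in every dimension $d\geq3$, the minimizers have a continuum of limit points for a dense set of data. In dimension three the threshold $5$ is optimal, and the same failure occurs for every approximation that is continuous with respect to the data, respects the symmetries, and has finite speed of propagation in the limit.

\medskip
\noindent{\bf Mathematics Subject Classification 2020 (MSC2020):} 35L71, 49J45, 35A02, 35A15.
\end{abstract}

\section{Introduction}

This paper is about the functionals
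\begin{equation}
\Iep(u):=\int_0^{+\infty}\!\!\int_{\re^d}\left\{\frac{\ep^2}{2}u_{tt}^2+\frac12|\nabla u|^2+\frac{|u|^{p+1}}{p+1}\right\}dx\,\frac{e^{-t/\ep}}{\ep}\,dt,
\label{defn:I}
\end{equation}
where $\ep>0$, $p>1$, and $u$ is subject to the conditions $u(0)=u_0$ and $u_t(0)=u_1$. By strict convexity there is exactly one minimizer $u_\ep$. E.~De Giorgi conjectured in~\cite{DG}, for odd integers $p$ and smooth compactly supported data, that $u_\ep$ has a limit as $\ep\to0^+$, and that the limit solves
\begin{equation}
u_{tt}-\Delta u+|u|^{p-1}u=0.
\label{eq:NLW}
\end{equation}
E.~Serra and P.~Tilli~\cite{ST} proved that this is true \emph{up to subsequences}, for all exponents and all data in $H^1\cap L^{p+1}$.

We prove that their theorem is false without subsequences. If $d\geq3$ and $p>5$, then for a dense set of data the family $\{u_\ep\}$ has a continuum of limit points. Our data are singular at one point, and the case of smooth data remains open.

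Elliptic regularization has been applied to many evolution problems, from mean curvature flow~\cite{Ilmanen} to maximal slope curves in metric spaces, for which we refer to~\cite{RSSS} and to the recent paper by M.~Gobbino and F.~Quattrocchi~\cite{GQ}, our starting point. A survey is given in~\cite{Stefanelli}. The general convergence theorems involve subsequences, which are then removed when the limit problem has a unique solution. For~(\ref{eq:NLW}) this happens when $p<(d+2)/(d-2)$, by~\cite{GV}, or as long as a smooth solution exists, by~\cite{Struwe}. Beyond these cases one could hope that the uniqueness of the minimizers would single out a distinguished weak solution. Removing subsequences for large $p$ is recorded as an open problem in~\cite{Tentarelli}.

Supercritical wave equations are known to be unstable in several ways~\cite{CCT,Lebeau,IMM}; see also~\cite{CIP,SWZ} for recent work on blow-up, and~\cite{QZ} on non-uniqueness of weak solutions. However, even non-uniqueness does not prevent a given approximation from converging. To exclude convergence one has to identify the limit of $u_\ep$ for data with many solutions, with almost no information on the minimizers. We do this in three steps.
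\begin{itemize}
\item By convexity alone, the minimizers have finite speed of propagation in the limit. Hence a symmetry that the data have in a ball is inherited by the limit points in a cone.
\item We build data from an infinite sequence of \emph{amplifiers}, which shrink to the origin and have rotational symmetries of increasing order. Symmetric perturbations are not amplified, and therefore the limit of $u_\ep$ is forced as long as the data are symmetric near the origin.
\item Non-symmetric perturbations are amplified so much that an arbitrarily small one, supported away from the origin, moves the forced limit by a fixed amount. A pointwise limit of continuous maps cannot behave in this way, by Baire's theorem.
\end{itemize}

Several ideas come from earlier work. Amplification of linear waves by a nonnegative time-dependent potential was shown in~\cite{CPR}; here the potential must be generated by a solution of~(\ref{eq:NLW}) itself. Instability at infinitely many scales is the source of non-uniqueness in~\cite{CJS,JS,ABC,CP}. Lack of selection for linear transport with rough vector fields was proved in~\cite{CCSp,CCS}, and Baire's theorem was used to produce counterexamples for wave equations in~\cite{GG}. We also use the vector field method of~\cite{Klainerman} and the relative energy of~\cite{Struwe}.

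\parag{Structure of the paper}
Section~\ref{sec:statements} contains the statements. Section~\ref{sec:local} establishes the locality of minimizers, and Section~\ref{sec:tools} collects some estimates for the wave equation. We construct one amplifier in Section~\ref{sec:amplifier}, and a cascade of them in Section~\ref{sec:cascade}. The proofs are completed in Section~\ref{sec:limit}, and Section~\ref{sec:open} is devoted to open questions.

\section{Notation and main results}\label{sec:statements}

We set $f(\sigma):=|\sigma|^{p-1}\sigma$, $F(\sigma):=|\sigma|^{p+1}/(p+1)$, and $\X:=H^1(\re^d)\cap L^{p+1}(\re^d)$. We write $\Box:=\partial_t^2-\Delta$ and $\partial:=(\partial_t,\nabla)$, and $L^1_\loc$ stands for $L^1_\loc([0,+\infty)\times\re^d)$.

\begin{defn}[Energy solution]
An \emph{energy solution} with datum $(u_0,u_1)$ is a distributional solution $u\in L^\infty_\loc([0,+\infty);\X)$ of~(\ref{eq:NLW}), with $u_t\in L^\infty_\loc([0,+\infty);L^2)$, that attains the datum and whose energy $\int\{\frac12|\partial u|^2+F(u)\}\,dx$ is, at almost every time, at most the energy of the datum.
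\end{defn}

Up to multiplying $u$ by a constant, the following is contained in~\cite[Theorem~1.1]{ST}.

\begin{thmbibl}[Convergence up to subsequences]\label{thm:ST}
Let $p>1$ and $(u_0,u_1)\in\X\times\X$. Then $\Iep$ has a unique minimizer $u_\ep$ with this datum, and every sequence $\ep_k\to0^+$ has a subsequence along which $u_{\ep_k}$ converges in $L^1_\loc$ to an energy solution with the same datum.
\end{thmbibl}

Our main result says that the subsequence is needed, and that no choice of it works for all data.

\begin{thm}[Non-convergence of minimizers]\label{thm:main}
Let $d\geq3$, let $p>5$, and let $\ep_k\to0^+$ be any sequence. Call a datum \emph{oscillating} if $\{u_{\ep_k}\}$ has continuum many limit points in $L^1_\loc$.
\begin{enumerate}
\item \emph{(Density).} Oscillating data are dense in $\X\times\X$.
\item \emph{(Small data with one singular point).} Let $d=3$ and $1\leq\sigma<\frac32-\frac2{p-1}$. There are oscillating data with $u_0\in H^\sigma(\re^3)\cap C^2(\re^3\setminus\{0\})$ and $u_1\in C^2(\re^3)$, supported in an arbitrarily small ball, and with $\|u_0\|_{\X}+\|u_0\|_{H^\sigma}+\|u_1\|_{C^2}$ arbitrarily small.
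\end{enumerate}
\end{thm}

\begin{rmk}[On the exponents]
If $d=3$ and $p<5$, energy solutions are unique by~\cite{GV}, and the whole family $\{u_\ep\}$ converges for all data. Thus the threshold $5$ cannot be lowered. The bound on $\sigma$ is the scaling-critical Sobolev exponent.
\end{rmk}

Only four properties of the minimizers enter the proof.

\begin{defn}[Local approximation scheme]\label{defn:scheme}
A \emph{local scheme} is a sequence of maps $\A_k:\X\times\X\to L^1_\loc$ with the following properties.
\begin{enumerate}
\item (Continuity) Each $\A_k$ is continuous.
\item (Consistency) For every datum $D$, every subsequence of $\{\A_k(D)\}$ has a further subsequence that converges to an energy solution with datum $D$.
\item (Symmetry) $\A_k(-D\circ\mathsf R)=-\A_k(D)\circ\mathsf R$ for every rotation $\mathsf R$ of $\re^d$.
\item (Locality) There is $c\geq1$ such that, whenever $D=D'$ in a ball $\{|x-x_0|<\rho\}$, the difference $\A_k(D)-\A_k(D')$ tends to $0$ in $L^1$ on compact subsets of the cone $\{|x-x_0|+ct<\rho\}$.
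\end{enumerate}
\end{defn}

\begin{thm}[No local scheme converges]\label{thm:general}
Let $d=3$ and $p>5$. There is a nonempty compact set $\mathcal K\subseteq\X\times\X$ such that, for every local scheme, the sequence $\{\A_k(D)\}$ has continuum many limit points for all $D$ in a dense $G_\delta$ subset of $\mathcal K$.
\end{thm}

\begin{rmk}[Other schemes]
The classical construction of weak solutions~\cite{Strauss}, in which $f$ is replaced by odd Lipschitz truncations, is a local scheme with $c=1$. Hence it does not converge either.
\end{rmk}

\section{Locality of minimizers}\label{sec:local}

\begin{prop}[Minimizers form a local scheme]\label{prop:local}
For every sequence $\ep_k\to0^+$, the maps $D\mapsto u_{\ep_k}$ form a local scheme with $c=4$. Locality also holds when one of the two minimizers comes from the problem in a lower dimension, and is extended to $\re^d$, together with its datum, as a constant in the remaining variables.
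\end{prop}

\begin{proof}
Consistency is Theorem~\ref{thm:ST}, and symmetry follows from the uniqueness of minimizers. Let $\|\cdot\|$ be the $L^2$ norm for the measure $\ep^{-1}e^{-t/\ep}dx\,dt$. As in~\cite{ST}, an integration by parts gives $\|y\|\leq2\ep\|y_t\|$ when $y(0)=0$. Therefore
\begin{equation}
\|y\|\leq4\ep^2\|y_{tt}\|\qquad\text{if }y(0)=y_t(0)=0.
\label{est:poincare}
\end{equation}

\parag{Continuity}
Write $J_D(y):=\Iep(u_0+tu_1+y)$ for $y$ with zero datum, and let $y$ and $y'$ minimize $J_D$ and $J_{D'}$. By strong convexity and minimality,
\[
\frac{\ep^2}2\|y_{tt}-y'_{tt}\|^2\leq J_D(y')-J_D(y)\leq[J_D(y')-J_{D'}(y')]+[J_{D'}(y)-J_D(y)].
\]
The minima are locally bounded, so both brackets tend to $0$ as $D'\to D$ in $\X\times\X$. We conclude by~(\ref{est:poincare}).

\parag{Locality}
Let $v$ be the difference of two minimizers whose data agree in the ball $\{|x-x_0|<\rho\}$, and restrict all norms to this ball. Comparison with $u_0+tu_1$ and~(\ref{est:poincare}) show that $\|v\|\leq C$ for $\ep\leq1$. Set
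\[
\xi(x):=\max\left\{e^{(\rho-|x-x_0|)/(8\ep)}-1,\,0\right\}.
\]
The function $\xi^2v$ has zero datum, so it is an admissible variation for both minimizers (slice by slice, for one of lower dimension). We subtract the two Euler--Lagrange equations. Since $f$ is increasing and $\nabla v\cdot\nabla(\xi^2v)\geq-|\nabla\xi|^2v^2$, we obtain $\ep\|\xi v_{tt}\|\leq\|v\nabla\xi\|$. Then~(\ref{est:poincare}) gives
\[
\|\xi v\|\leq4\ep\|v\nabla\xi\|\leq\tfrac12\|(\xi+1)v\|,
\]
whence $\|\xi v\|\leq C$. Finally, $\xi^2e^{-t/\ep}\to+\infty$ uniformly on compact subsets of $\{|x-x_0|+4t<\rho\}$.
\end{proof}

\section{Estimates for the wave equation}\label{sec:tools}

From now on $d=3$ and $p>5$, and we set
\[
\alpha:=\frac2{p-1},\qquad\kappa:=\frac12-\alpha\in\left(0,\frac12\right),\qquad\delta:=\frac\kappa{20}.
\]
Exponents written as $O(1)$ depend \emph{only} on $p$.

We use cylindrical coordinates $(r,\varphi,x_3)$. A function is \emph{$m$-odd} if it changes sign under the rotation $\varphi\mapsto\varphi+\pi/m$. This property is preserved by~(\ref{eq:NLW}), and an $m'$-odd function is $m$-odd when $m'/m$ is an odd integer. By Wirtinger's inequality, $m$-odd functions satisfy
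\begin{equation}
\|w/r\|_2\leq m^{-1}\|r^{-1}\partial_\varphi w\|_2\leq m^{-1}\|\nabla w\|_2.
\label{est:wirt}
\end{equation}

Let $\G g$ be the solution of $\Box w=g$ with zero datum, and let $\G^*$ be the adjoint operator, which integrates over forward cones. Kirchhoff's formula reads
\begin{equation}
\G g(t,x)=\int_0^t\frac{dt'}{4\pi(t-t')}\int_{|y-x|=t-t'}g(t',y)\,dS_y=\frac12\iint_{|y_3-x_3|<t-t'}\langle g\rangle\,dt'\,dy_3,
\label{eq:kirchhoff}
\end{equation}
where $\langle g\rangle$ is the average of $g(t',\cdot,y_3)$ on the horizontal circle with center $(x_1,x_2)$ and radius $[(t-t')^2-(y_3-x_3)^2]^{1/2}$. We have
\begin{gather}
\|\G g(t)\|_q\leq\int_0^t(t-t')\|g(t')\|_q\,dt',\qquad\|\partial\G g(t)\|_2\leq\int_0^t\|g(t')\|_2\,dt',
\label{est:basic}\\
\|\G(Vw)(t)\|_\infty\leq Ct^{1/2}\int_0^t\|V(t')\|_\infty\|\nabla w(t')\|_2\,dt'.
\label{est:trace}
\end{gather}
The last estimate follows from~(\ref{eq:kirchhoff}) and the scale-invariant trace inequality $\|w\|_{L^4(S)}\leq C\|\nabla w\|_2$ on spheres $S$.

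A \emph{regular solution} is a solution in $C^0_tH^4\cap C^1_tH^3$ with compactly supported datum. Regular solutions exist locally, are unique, propagate with speed one, and continue as long as they stay bounded (see~\cite{Sogge}). If $|u|\leq L$ on $[0,T]$, with $L\geq1$, then $\|f(u)\|_{H^{i-1}}\leq CL^{p-1}\|u\|_{H^{i-1}}$. By induction on $i\leq4$, the energy estimate gives
\begin{equation}
\|(u,u_t)(t)\|_{H^i\times H^{i-1}}\leq C_TL^{O(1)}\Big(\|(u,u_t)(0)\|_{H^i\times H^{i-1}}+\sup_{[0,T]}\|u\|_2\Big).
\label{est:reg}
\end{equation}

We need a version of the stability theorem of~\cite{Struwe} in which the size of the regular solution enters only polynomially.

\begin{prop}[Weak--strong stability]\label{prop:ws}
Let $u$ be a regular solution on $[0,T]$, with $T\leq1$ and $|u|+|u_t|\leq L$ for some $L\geq1$. Let $w$ be an energy solution, and set
\[
v:=w-u,\qquad e(t):=\int\left\{\tfrac12v^2+\tfrac12|\partial v|^2+F(v)\right\}dx.
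\]
Assume that $e(0)\leq e_0$ for some $e_0>0$, and that $\|f'(u)v\|_2\leq\lambda(t)\|v\|_{H^1}$ for almost every $t$, with $\int_0^T\lambda\leq\Lambda$.

There are $\nu=\nu(p)>0$ and $c_\Lambda=c_\Lambda(p)>0$ such that, if $L^pe_0^\nu\leq c_\Lambda$, then $e(t)\leq2e^{\Lambda+1}e_0$ for almost every $t\in[0,T]$. In particular, $w=u$ if the data coincide.
\end{prop}

\begin{proof}
The energy of $w$ minus the energy of $u$ is $I+H$, where
\begin{gather*}
I:=\int\left\{\partial u\cdot\partial v+f(u)v+\tfrac12f'(u)v^2\right\}dx,\\
H:=\int\left\{\tfrac12|\partial v|^2+F(u+v)-F(u)-f(u)v-\tfrac12f'(u)v^2\right\}dx.
\end{gather*}
Hence $H(t)\leq H(0)+I(0)-I(t)$. Testing the equation for $v$ with $u_t$, we find
\[
-I'=\int\left\{u_t\left[f(u+v)-f(u)-f'(u)v-\tfrac12f''(u)v^2\right]-f'(u)vv_t\right\}dx.
\]
Let $\rho(t):=\int(|v|^3+|v|^p)\,dx$. This function is continuous, because $v\in C^0_tL^2\cap L^\infty_tL^{p+1}$. Distinguishing the cases $|v|\leq|u|$ and $|v|>|u|$, we obtain
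\[
-I'\leq CL^p\rho+\lambda e,\qquad\left|H+\tfrac12\|v\|_2^2-e\right|\leq CL^p\rho.
\]
Since the derivative of $\frac12\|v\|_2^2$ is at most $e$, Gronwall's lemma yields
\[
e(t)\leq e^{\Lambda+1}\Big(e_0+CL^p\max_{[0,t]}\rho\Big).
\]
Interpolation among $L^2$, $L^6$ and $L^{p+1}$ gives $\rho\leq Ce^{1+\nu}$ when $e\leq1$, for some $\nu>0$. For instance, if $p>6$, then $\int|v|^p\leq Ce^{1+2/(p-5)}$.

As long as $CL^p\max\rho\leq e_0$ we have $e\leq2e^{\Lambda+1}e_0$, and hence $CL^p\rho\leq e_0/2$ if $c_\Lambda$ is small. The conclusion follows from the continuity of $\rho$.
\end{proof}

\section{Construction of an amplifier}\label{sec:amplifier}

We look for a global $m$-odd solution $B$ whose potential $f'(B)$ acts on slowly varying waves as a sequence of strong impulses. Throughout the section $m$ is a large integer, and constants do not depend on $m$.

\subsection{A decay estimate for $m$-odd functions}

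The vector fields
\[
Z_1:=t\partial_t+x\cdot\nabla,\qquad Z_2:=t\partial_3+x_3\partial_t,\qquad Z_3:=m^{-1}\partial_\varphi
\]
commute with each other and preserve $m$-oddness. Moreover $\Box Z_1=(Z_1+2)\Box$, while $Z_2$ and $Z_3$ commute with $\Box$.

\begin{lemma}[Pointwise decay]\label{lemma:KS}
Let $u\in\bigcap_{i\leq5}C^i(\re;H^{5-i})$ be $m$-odd and supported in $\{|x|\leq|t|+C\}$, and set
\[
A(u):=\sum_{|I|\leq4}\Big(\inf_t\|\partial Z^Iu(t)\|_2+\|\Box Z^Iu\|_{L^1(\re;L^2)}\Big).
\]
Then at every point $(t,x)$ with $|x_3|<t$ we have
\[
|u(t,x)|\leq Cm^{-1}t^{-1/2}A(u)+Ct^2\sup_{t/3\leq t'\leq3t}\|\Box u(t')\|_\infty.
\]
\end{lemma}

\begin{proof}
Let $\tau\geq0$ be a $1$-Lipschitz function of $(r,x_3)$. The energy flux of a function $w$ through the graph $\{t=\tau(x)\}$ has density
\[
\tfrac12|\partial w|^2+w_t\nabla w\cdot\nabla\tau\geq\tfrac12r^{-2}|\partial_\varphi w|^2.
\]
Therefore the energy identity and~(\ref{est:wirt}) give
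\begin{equation}
\sum_{|I|\leq4}\int|Z^Iu|^2(\tau(x),x)\,\frac{dx}{r^2}\leq Cm^{-2}A(u)^2.
\label{est:flux}
\end{equation}
We choose a suitable graph through the given point $P$.

\parag{The case $t\leq|x|$}
The point lies on the graph of $\tau=(x_3^2+\theta^2r^2)^{1/2}$ for some $\theta\in(0,1]$. We parametrize it by $t=\theta r\cosh\beta$ and $x_3=\theta r\sinh\beta$. Then $Z_1,Z_2,Z_3$ are the derivatives with respect to $\log r$, $\beta$, $m\varphi$, and $dx/r^2=t\,d(\log r)\,d\beta\,d\varphi$. Since $u$ is $2\pi$-periodic in $m\varphi$, the conclusion follows from~(\ref{est:flux}) and the embedding $H^2\subseteq L^\infty$ in a box of fixed size in these three variables.

\parag{The case $t>|x|$}
The point lies on the graph of $\tau=(s^2+|x|^2)^{1/2}$ for some $s>0$. We parametrize it by
\[
r=s\sinh\rho,\qquad t=s\cosh\rho\cosh\beta,\qquad x_3=s\cosh\rho\sinh\beta,
\]
so that $Z_2=\partial_\beta$ and $dx/r^2=t\coth\rho\,d\rho\,d\beta\,d\varphi$. We endow it with the hyperbolic metric $d\rho^2+\cosh^2\!\rho\,d\beta^2+\sinh^2\!\rho\,d\varphi^2$, whose Laplacian satisfies
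\[
\Delta_{\mathbb H}u=Z_1^2u+2Z_1u-s^2\Box u.
\]
On the geodesic ball $\mathcal B$ with center $P$ and radius $1$, the functions $\rho$, $\beta$ and $\log t$ differ by at most $1$ from their values at $P$. The level sets of $\rho$ bound convex sets, so their area inside $\mathcal B$ is uniformly bounded. By the Sobolev embedding in the variables $(\beta,m\varphi)$ and~(\ref{est:flux}), for $i\leq2$ we obtain
\[
\|Z_1^iu\|_{L^2(\mathcal B)}^2\leq C\int_{|\rho-\rho_P|\leq1}\ \sup_{|\beta-\beta_P|\leq1,\ \varphi}|Z_1^iu|^2\,d\rho\leq Ct^{-1}m^{-2}A(u)^2.
\]
We conclude by the elliptic estimate $|u(P)|\leq C\|u\|_{L^2(\mathcal B)}+C\|\Delta_{\mathbb H}u\|_{L^2(\mathcal B)}$.
\end{proof}

\subsection{Waves that concentrate on a thin layer}

Let $\chi_1\in C_c^\infty((1/4,2))$ be equal to $1$ on $[1/2,3/2]$, and let $\chi_2\in C_c^\infty((-1,1))$ be equal to $1$ on $[-1/2,1/2]$. We define $a>0$ and $\omega$ by
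\[
a^{p-1}=m^{2-\delta},\qquad\omega(t):=a(1+m|t|)^{-1/2}.
\]

\begin{prop}[A single layer]\label{prop:flash}
For large $m$, the solution $\phi$ of~(\ref{eq:NLW}) with datum
\[
\phi(0)=a\chi_1(r)\chi_2(mx_3)\cos(m\varphi),\qquad\phi_t(0)=0
\]
is regular for all $t\in\re$, and satisfies $|\phi|+m^{-1}|\phi_t|\leq C\omega(t)$.
\end{prop}

\begin{proof}
Let $\phi^0:=0$, and let $\phi^{n+1}$ solve $\Box\phi^{n+1}=-f(\phi^n)$ with the given datum. The iterates are even in $t$, $m$-odd, and supported in
\[
\Sigma:=\{|x|\leq|t|+3,\ |x_3|\leq|t|+1/m\}.
\]
They belong to $\bigcap_{i\leq6}C^i(\re;H^{6-i})$ because $f\in C^5$. The vectors $U^n:=(\phi^n,\phi^n_t/m)$ satisfy $\Box U^{n+1}=-\mathbf f(U^n)$, where $\mathbf f(U):=(f(U_1),f'(U_1)U_2)$ is of class $C^4$ and homogeneous of degree $p$.

We use the fields $Z_i$ and Lemma~\ref{lemma:KS} with $t$ replaced by $t+2/m$, so that the lemma covers all of $\Sigma\cap\{t\geq0\}$. We prove by induction that
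\begin{equation}
A(U^n)\leq C_1am^{1/2},\qquad|U^n|\leq C_2\,\omega(t),
\label{est:induction}
\end{equation}
for suitable $C_1$ and $C_2$. Below, $C$ does not depend on $n$, $C_1$, $C_2$.
\begin{itemize}
\item Step~1. For $i\leq6$, the function $a^{-1}m^{-i}\partial_t^i\phi^n(0)$ is bounded in $C^{6-i}$ with respect to the variables $(r,m\varphi,mx_3)$. This follows from the equation, by induction on $i$. In the variables $(mt,r,m\varphi,mx_3)$ the fields $Z_i$ have affine coefficients independent of $m$. The support of the datum has volume at most $C/m$, and hence
\[
\|\partial Z^IU^n(0)\|_2\leq Cam^{1/2}\qquad\text{for }|I|\leq4.
\]

\item Step~2. For a point $P$ of space-time, we apply Moser's inequality
\[
\|\mathbf f(U)\|_{H^4([-1,1]^3)}\leq C\|U\|_{L^\infty([-1,1]^3)}^{p-1}\|U\|_{H^4([-1,1]^3)}
\]
to the function $y\mapsto U^n(e^{y_1Z_1+y_2Z_2+y_3Z_3}P)$. These flows have Jacobians bounded above and below, and $1+m|t|$ varies by a bounded factor on every such cube that meets $\Sigma$. Fix $b\in(1,p-4)$. Squaring and integrating with respect to $P$, we obtain for $|I|\leq4$
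\[
\int(1+m|t|)^b\|Z^I\mathbf f(U^n)\|_2^2\,dt\leq C\sum_{|I'|\leq4}\int(1+m|t|)^b(C_2\omega)^{2p-2}\|Z^{I'}U^n\|_2^2\,dt.
\]
By~(\ref{est:wirt}) and the energy estimate, $\|Z^{I'}U^n(t)\|_2\leq(3+|t|)A(U^n)/m$. Since $b<p-4$, the right-hand side is at most $C(C_2a)^{2p-2}m^{-3}A(U^n)^2$. Since $b>1$, the Cauchy--Schwarz inequality gives
\[
\|Z^I\mathbf f(U^n)\|_{L^1(\re;L^2)}\leq CC_2^{p-1}m^{-\delta}A(U^n).
\]

\item Step~3. The previous steps give $A(U^{n+1})\leq C(1+C_1C_2^{p-1}m^{-\delta})am^{1/2}$. Since $(t+2/m)^2\omega(t)^{p-1}\leq Cm^{-\delta}$, Lemma~\ref{lemma:KS} gives
\[
|U^{n+1}|\leq C\left(a^{-1}m^{-1/2}A(U^{n+1})+C_2^pm^{-\delta}\right)\omega(t)
\]
for $t\geq0$, and by parity for all $t$. The induction closes if we choose $C_1$, then $C_2$, and then $m$ large enough.
\end{itemize}
The iterates are uniformly bounded, so by~(\ref{est:basic}) they converge locally uniformly to a bounded solution. This solution is regular, and inherits the pointwise bound in~(\ref{est:induction}).
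\end{proof}

\subsection{Superposition of layers}

We fix an integer $N\geq3$, on which constants may now depend, and we set
\[
R:=N+3,\qquad K:=m^{\delta^3},\qquad J:=\lceil Km^\delta\rceil,\qquad h:=\frac1{40J}.
\]
For $1\leq|k|\leq N$ and $1\leq i\leq J$ we consider the translates of $\phi$ and their \emph{cores}
\[
\phi_{ki}(t,x):=\phi(t-k,x-4ihe_3),\qquad\mathcal C_{ki}:=\{|t-k|\leq h,\ |x_3-4ih|\leq|t-k|+1/m\}.
\]
The cores are pairwise disjoint. The sum $\Phi:=\sum\phi_{ki}$ is even in $t$. The \emph{amplifier} $B$ is the solution of~(\ref{eq:NLW}) with datum $(\Phi(0),0)$. It is $m$-odd and supported in $\{|x|\leq R+t\}$.

Since $J\leq m^{2\delta}$ and $a\leq m^{1/2-20\delta}$, for $t\geq0$ we have
\begin{equation}
\sum_{k,i}\left(|\phi_{ki}|+m^{-1}|\partial_t\phi_{ki}|\right)(1-\one_{\mathcal C_{ki}})\leq\frac{CJa}{\sqrt{mh(1+t)}}\leq\frac\eta{\sqrt{1+t}},\qquad\eta:=m^{-16\delta}.
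\label{est:tails}
\end{equation}
We also introduce the function of $(t,x_3)$
\[
W:=1+\sum_{k,i}\omega(t-k)^{p-1}\one_{\mathcal C_{ki}}.
\]
Let $T:=2N+4$. Since $p>5$, we have
\begin{equation}
\iint_{\mathcal C_{ki}}\omega(t-k)^{p-1}dt\,dx_3\leq Cm^{-\delta},\qquad\int_0^T\|W(t)\|_\infty\,dt\leq Cm^{1-\delta}.
\label{est:W}
\end{equation}
In particular, $\G W\leq CK$ on $[0,T]$ by~(\ref{eq:kirchhoff}).

\begin{prop}[The amplifier is global]\label{prop:B}
For large $m$, the solution $B$ is regular for all $t\geq0$, and
\begin{equation}
\Big|B-\sum_{k,i}\phi_{ki}\one_{\mathcal C_{ki}}\Big|\leq m^{-\delta}(1+t)^{-1/2}.
\label{est:B}
\end{equation}
Moreover $\|B(0)\|_{H^4}\leq m^{O(1)}$, $|B|\leq m$ everywhere, $|B|\leq t^{-1/2}$ for $t\geq R$, and
\[
\int_0^{+\infty}(R+t)\|B(t)\|_\infty^{p-1}\,dt\leq Cm^{1-\delta}.
\]
\end{prop}

\begin{proof}
The $H^4$ bound follows from~(\ref{est:reg}) applied to $\phi$, and the other bounds follow from~(\ref{est:B}). To prove~(\ref{est:B}) we estimate $z:=B-\Phi$, which has zero datum and solves $\Box z=-g$ with $g:=f(B)-\sum f(\phi_{ki})$.

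\parag{A linear estimate}
We work on $[0,T']$, with $T'\leq T$. Let $|V|\leq CW$, with $V$ invariant under the rotation by $\pi/m$. Let $y$ be bounded, $m$-odd, and supported in $\{|x|\leq R+t\}$. We claim that, for $\lambda>0$,
\begin{equation}
|\Box y+Vy|\leq C\lambda W,\quad y(0)=0,\quad|y_t(0)|\leq C\lambda\qquad\Longrightarrow\qquad|y|\leq m^\delta\lambda.
\label{est:linear}
\end{equation}
Let $Py:=-\G(Vy)$ and $\|y\|_E:=\sup_t\|\nabla y(t)\|_2$. From~(\ref{est:W}), (\ref{est:wirt}), (\ref{est:basic}) and~(\ref{est:trace}) we obtain
\begin{gather*}
\|Py\|_\infty\leq CK\|y\|_\infty,\qquad\|Py\|_E\leq Cm\|y\|_\infty,\\
\|Py\|_E\leq Cm^{-\delta}\|y\|_E,\qquad\|Py\|_\infty\leq Cm\|y\|_E.
\end{gather*}
With $l:=\lceil2/\delta\rceil+3$, the last three estimates give $\|P^ly\|_\infty\leq Cm^{-\delta}\|y\|_\infty$. By assumption $y=y_0+Py$ with $|y_0|\leq CK\lambda$. Hence $y=\sum_{i<l}P^iy_0+P^ly$, and $\|y\|_\infty\leq CK^l\lambda$. Since $K^l\leq m^{3\delta^2}$, the claim follows.

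\parag{Bounded times}
As long as $|z|\leq1$, we apply~(\ref{est:linear}) to $z$, with $V:=\int_0^1f'(\Phi+\theta z)\,d\theta$. By~(\ref{est:tails}),
\[
|\Box z+Vz|=\Big|f(\Phi)-\sum f(\phi_{ki})\Big|\leq C\eta W.
\]
Thus $B$ exists on $[0,T]$, and $|z|\leq m^\delta\eta$ there. Next, $|z_{tt}(0)|\leq C\eta$ and
\[
|\Box z_t+f'(B)z_t|\leq\sum|f'(B)-f'(\phi_{ki})|\,|\partial_t\phi_{ki}|\leq Cm^{1+\delta}\eta W.
\]
Here we used that $|B-\phi_{ki}|\leq2m^\delta\eta$ in $\mathcal C_{ki}$, and~(\ref{est:tails}) outside it. So $|z_t|\leq m^{1+2\delta}\eta$ by~(\ref{est:linear}), and therefore
\begin{equation}
|g|+m^{-1}|g_t|\leq Cm^{2\delta}\eta W\qquad\text{on }[0,T].
\label{est:g}
\end{equation}

\parag{Radiation from the cores}
Let $\xi\in C_c^\infty((0,N+2))$ be equal to $1$ on $[1/2,N+1]$, and let $z_1:=-\G(\xi(t)g)$. We claim that
\begin{equation}
|z_1|\leq CKm^{2\delta}\eta(1+t)^{-1}\leq m^{-13\delta}(1+t)^{-1}.
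\label{est:z1}
\end{equation}
For $t\leq T$ this follows from~(\ref{est:g}). For $t\geq T$ we differentiate the formula
\[
z_1(t,x)=-\frac1{4\pi}\int\frac{(\xi g)(t-|x-y|,y)}{|x-y|}\,dy
\]
with respect to the angle $\varphi$ of $x$. The source is supported in a fixed compact set $E$, and where the integrand is nonzero we have $|x-y|\geq t/2$ and $|\partial_\varphi|x-y||\leq Cr/t$. A horizontal circle whose center is at distance $r$ from the axis has at most a fraction $C/(1+r)$ of its length in a fixed disk. So~(\ref{eq:kirchhoff}), (\ref{est:W}) and~(\ref{est:g}) give
\[
|\partial_\varphi z_1|\leq C\,\frac rt\,m^{1+2\delta}\eta\,\G(W\one_E)\leq C\,\frac rt\,m^{1+2\delta}\eta\,\frac K{1+r}.
\]
Since $z_1$ is $m$-odd, it vanishes somewhere on every arc of angle $\pi/m$. This proves~(\ref{est:z1}).

\parag{Large times}
As long as $|z|\leq m^{-12\delta}(1+t)^{-1/2}$, estimate~(\ref{est:tails}) gives
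\[
|(1-\xi)g|\leq Cm^{-12p\delta}(1+t)^{-p/2}.
\]
A sphere has area at most $4\pi(R+t')^2$ inside the ball $\{|y|\leq R+t'\}$, and
\[
\min\left\{t-t',\frac{(R+t')^2}{t-t'}\right\}\leq\frac{2(R+t')^2}{R+t}.
\]
Hence~(\ref{eq:kirchhoff}) yields
\[
|z-z_1|\leq\frac{Cm^{-12p\delta}}{1+t}\int_0^t(1+t')^{2-p/2}\,dt'\leq\frac{Cm^{-12p\delta}}{\sqrt{1+t}}.
\]
Together with~(\ref{est:z1}), this improves the assumed bound on $z$, which therefore holds for all times. Now~(\ref{est:B}) follows from~(\ref{est:tails}).
\end{proof}

\subsection{Amplification}

We show that $f'(B)$ multiplies the integral of a source located near the origin by a factor of order $K^N$. This is an arbitrarily large power of $m$, whereas the size of $B$ is $m^{O(1)}$. We write $\|g\|$ for the total variation of a measure $g$.

\begin{prop}[Gain of the amplifier]\label{prop:gain}
There is $C_0=C_0(p)$ such that, for large $m$, there is a number $G\geq K^N/C$ with the following property. Let $0<t_0\leq m^{-C_0}$ and $t_1\geq R$. Let $V$ be bounded and continuous on $[t_0,t_1]\times\re^3$, zero elsewhere, and such that
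\begin{equation}
\int_{t_0}^{t_1}t\,\|V(t)-f'(B(t))\|_\infty\,dt\leq m^{-\delta}.
\label{hp:V}
\end{equation}
Let $g$ and $\tilde g$ be finite measures, with $g$ supported in $[0,t_0]\times\{|x|\leq8t_0\}$ and $\tilde g=g-V\G\tilde g$. Then
\[
\|\tilde g\|\leq G\left|\int dg\right|+\frac G{100}\|g\|,\qquad\left|\int\vartheta\,d\tilde g\right|\geq G\left|\int dg\right|-\frac G{100}\|g\|
\]
for every continuous function $\vartheta$ with $|\vartheta|\leq1$ and $\vartheta=1$ for $t\leq R$.
\end{prop}

\begin{proof}
On bounded continuous functions on $[0,t_1]\times\re^3$ we consider the operators
\[
P\psi:=-\G^*(V\psi),\qquad P_k\psi:=-\G^*\left(\one_{\{|t-k|\leq h\}}f'(B)\psi\right)\quad(1\leq k\leq N),
\]
and we set $P_0:=P-\sum_{k\geq1}P_k$ and $\Pi:=P_1P_2\cdots P_N$. The operator $(-1)^N\Pi$ is positive. We define $G:=|\Pi1(0,0)|$.

\parag{The leading term}
From~(\ref{est:B}), (\ref{hp:V}) and~(\ref{est:W}) we obtain $\|P_0\|\leq Cm^{-\delta}$ and $\|P_k\|\leq CK$. On the region $\{t\geq k-h\}$ the norm of $P_k$ is at most $Cm^{-\delta}$, because a forward cone with vertex in this region meets at most three of the cores $\mathcal C_{ki}$.

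We expand $\sum_lP^l$ as a sum of words in $P_0,\dots,P_N$. By causality, a word vanishes unless its nonzero indices are nondecreasing. The first occurrence of each $P_k$ with $k\geq1$ costs a factor $CK$, and every other letter costs $Cm^{-\delta}$. Thus the words of length at most $N$ other than $\Pi$ contribute $CK^{N-1}$. The longer words contribute at most
\[
\sum_{l>N}(N+1)^l(CK)^N(Cm^{-\delta})^{l-N}\leq CK^Nm^{-\delta}.
\]
We conclude that
\begin{equation}
\|(I-P)^{-1}-\Pi\|\leq CK^{N-1}.
\label{est:words}
\end{equation}

\parag{Lower bound for $G$}
For a small constant $c_0>0$, let $E_k$ be the set where
\[
|t-k|\leq\frac{c_0}m,\qquad\min_i|x_3-4ih|\leq\frac1{2m},\qquad\frac12\leq r\leq\frac32,\qquad|\cos(m\varphi)|\geq\frac12,
\]
and let $E_0:=\{(0,0)\}$. By Proposition~\ref{prop:flash} and~(\ref{est:B}), we have $|B|\geq a/4$ on $E_k$ for $k\geq1$.

We apply the forward version of~(\ref{eq:kirchhoff}) to $\one_{E_{k+1}}$, at a point of $E_k$. The circles involved have radius $\rho\in[0.99,1.01]$, and we claim that each of them has a fixed fraction of its length in $E_{k+1}$. For $k=0$ this is clear. For $k\geq1$ the center is at distance $r_0\in[1/2,3/2]$ from the axis, so the circle contains an arc along which $r$ goes from $1.3$ to $1.4$. On this arc, the derivative of $\varphi$ with respect to the angle at the center is $(r^2+\rho^2-r_0^2)/(2r^2)$, which lies between two positive constants. For large $m$ this proves the claim.

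The projection of $E_{k+1}$ on the $(t,x_3)$ plane has area $2c_0J/m^2$. Hence on $E_k$
\[
\G^*\left(f'(B)\one_{E_{k+1}}\right)\geq Ja^{p-1}m^{-2}/C\geq K/C,
\]
and therefore $G\geq K^N/C$.

\parag{The leading term is almost constant near the origin}
Let $|\psi|\leq1$, so that $|P_3\cdots P_N\psi|\leq CK^{N-2}$. On $[0,3]$, the functions $B$ and $f'(B)$ are bounded by $m^{O(1)}$ in $L^\infty_t(H^1\cap L^\infty)$, by conservation of energy. A first energy estimate bounds $P_2\cdots P_N\psi$ in the same space by $m^{O(1)}K^{N-2}$. A second one gives a bound of the same form for $\Pi\psi$ in $L^\infty_tH^2\cap W^{1,\infty}_tH^1$, which embeds in $C^{0,1/2}$. If $C_0$ is large, we deduce from~(\ref{est:words}) that
\[
\left|(I-P)^{-1}\psi-\Pi\psi(0,0)\right|\leq CK^{N-1}\leq G/100\qquad\text{on the support of }g.
\]

\parag{Conclusion}
By Fubini's theorem, $\int\psi\,d\tilde g=\int(I-P)^{-1}\psi\,dg$. Positivity gives $|\Pi\psi(0,0)|\leq G$, and $\Pi\vartheta=\Pi1$. Both inequalities follow.
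\end{proof}

\section{A cascade of amplifiers}\label{sec:cascade}

We choose large integers $M$, $Q$, $N$, $m_0$, \emph{in this order}, with $m_0$ odd. For $j\geq0$ we set
\[
m_j:=m_0^{Q^j},\qquad\ell_j:=m_j^{-M},\qquad\tau_j:=\ell_j^\kappa.
\]
Let $B_j(t,x):=\ell_j^{-\alpha}B(t/\ell_j,x/\ell_j)$, where $B$ is the amplifier with $m=m_j$, and let $G_j$ be its gain. We define $\Gamma_0:=1$ and $\Gamma_{j+1}:=\Gamma_jG_j/2$. The parameters have the following roles.
\begin{itemize}
\item The choice of $M$ makes $m_j^{O(1)}$ an arbitrarily small power of $\ell_j^{-1}$.
\item The choice of $Q$ makes $\tau_{j+1}=\ell_j^{\kappa Q}$ an arbitrarily large power of $\ell_j$.
\item The choice of $N$ makes $\Gamma_j$ larger than any given power of $\ell_j^{-1}$ for $j\geq1$, because $\Gamma_j\geq m_{j-1}^{(N-1)\delta^3}$ and $\ell_j^{-1}=m_{j-1}^{MQ}$.
\item The choice of $m_0$ absorbs multiplicative constants.
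\end{itemize}
The function $B_j$ solves~(\ref{eq:NLW}), and is supported in $\{|x|\leq R\ell_j+t\}$. Since $R\ell_j\leq\tau_j^2$, Proposition~\ref{prop:B} gives
\begin{gather}
|B_j|\leq\ell_j^{-1},\qquad|B_j|\leq\tau_jt^{-1/2}\quad\text{for }t\geq\tau_j^2,
\label{est:Bj}\\
\int_0^{+\infty}(R\ell_j+t)\|B_j(t)\|_\infty^{p-1}\,dt\leq Cm_j^{1-\delta}.
\label{est:Bj-int}
\end{gather}

\subsection{The symmetric background}

Let $\chi\in C_c^\infty(\re^3)$ be radial and equal to $1$ for $|x|\leq10$. We set
\[
D_j:=\left(1-\chi(x/\tau_{j+1})\right)B_j(0),\qquad u_0:=\sum_{j\geq0}D_j.
\]
Being $m_j$-odd, $B_j(0)$ vanishes at the origin together with its gradient. Using $H^4\subseteq C^2\cap W^{3,6}$ we obtain
\begin{equation}
\|B_j(0)-D_j\|_{H^3}\leq C\tau_{j+1}^{1/2}\|B_j(0)\|_{H^4}\leq\ell_j^{-O(1)}\tau_{j+1}^{1/2}.
\label{est:cut}
\end{equation}
By scaling, $\|B_j(0)\|_{H^\sigma}\leq m_j^{O(1)}\ell_j^{1+\kappa-\sigma}$ for $0\leq\sigma\leq4$, and $\int F(B_j(0))\leq m_j^{O(1)}\tau_j^2$. Hence
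\begin{equation}
\|D_j\|_{H^1}^2+\|D_j\|_{p+1}^{p+1}\leq\tau_j.
\label{est:Dj}
\end{equation}
So $u_0\in\X$, and $u_0$ is of class $C^2$ outside the origin. If $\sigma<1+\kappa$ is given before $M$ is chosen, then also $u_0\in H^\sigma$. Both norms of $u_0$ tend to $0$ as $m_0\to+\infty$. We stress that $u_0$ is $m_j$-odd in the ball $\{|x|<10\tau_j\}$, for every $j$.

\begin{lemma}[Truncated backgrounds]\label{lemma:background}
The solution $\bar u_n$ with datum $(D_0+\dots+D_n,0)$ is regular on $[0,1]$. For $0\leq j\leq n$ it satisfies
\begin{align}
|\bar u_n-B_j|&\leq3&&\text{if }t\geq\tau_{j+1}^2\text{ and }t+|x|\leq10\tau_j,\label{est:ubar1}\\
|\bar u_n|&\leq3\ell_j^{-1}&&\text{if }t+|x|\geq3\tau_{j+1}^2.\label{est:ubar2}
\end{align}
For $j=n$ the conditions involving $\tau_{j+1}$ can be omitted.
\end{lemma}

\begin{proof}
Let $y_j$ be the solution with datum $(D_j+\dots+D_n,0)$, and let $y_{n+1}:=0$. We prove by descending induction that $y_j$ is regular on $[0,1]$, and that
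\begin{equation}
z:=y_j-y_{j+1}-B_j\qquad\text{satisfies}\qquad|z|\leq\tau_{j+1}^{1/4}.
\label{est:zj}
\end{equation}
Let $H:=y_{j+1}\one_{\{t\geq\tau_{j+1}\}}$. The inductive assumption and~(\ref{est:Bj}) give $|H|\leq2\tau_{j+1}^{1/2}$. For $t\leq\tau_{j+1}$ the functions $y_{j+1}$ and $y_j-y_{j+1}$ have disjoint supports. Therefore, at all times,
\[
\Box z+Vz=f(B_j)+f(H)-f(B_j+H),\qquad V:=\int_0^1f'(B_j+H+\theta z)\,d\theta,
\]
and the right-hand side is bounded by $\ell_j^{-O(1)}\tau_{j+1}^{1/2}$.

The function $z$ is $m_j$-odd. As long as $|z|\leq1$, estimate~(\ref{est:wirt}) gives $\|Vz\|_2\leq\lambda_j(t)\|\nabla z\|_2$, where
\begin{equation}
\lambda_j(t):=\frac C{m_j}\left(1+(R\ell_j+t)\|B_j(t)\|_\infty^{p-1}\right),\qquad\int_0^1\lambda_j\leq Cm_j^{-\delta}
\label{defn:lambda}
\end{equation}
by~(\ref{est:Bj-int}). From~(\ref{est:cut}) and Gronwall's lemma we obtain $\|\nabla z\|_2\leq\ell_j^{-O(1)}\tau_{j+1}^{1/2}$. Then~(\ref{est:cut}), (\ref{est:basic}) and~(\ref{est:trace}) give a bound of the same form for $\|z\|_\infty$. Since $Q$ is large, this proves~(\ref{est:zj}).

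It follows that $|y_j-\sum_{i=j}^nB_i|\leq1$. By~(\ref{est:Bj}) we have $\sum_{i>j}|B_i|\leq2$ when $t\geq\tau_{j+1}^2$, and hence, in view of the supports, when $t+|x|\geq3\tau_{j+1}^2$. Finally, $\bar u_n=y_0$ coincides with $y_j$ where $t+|x|\leq10\tau_j$. These facts imply~(\ref{est:ubar1}) and~(\ref{est:ubar2}).
\end{proof}

\subsection{Breaking the symmetry}

Let $\Psi\in C_c^\infty(\{5<|x|<6\})$ be nonnegative, with integral $1$. To a bounded sequence $s=(s_j)_{j\geq1}$ we associate the initial velocity
\[
u_1^s(x):=\sum_{j\geq1}\frac{s_j}{\Gamma_j\tau_j^3}\,\Psi(x/\tau_j).
\]
Since $N$ is large, the series converges in $C^2$ uniformly for $\|s\|_\infty\leq1$, and its sum tends to $0$ in $C^2$ as $m_0\to+\infty$.

If $s$ is supported in $\{1,\dots,n\}$, let $u_n^s$ be the regular solution with datum $(D_0+\dots+D_n,u_1^s)$. We say that $s$ is \emph{$n$-admissible} if this solution exists on $[0,\tau_0]$ and satisfies $|u_n^s-\bar u_n|\leq1$ there. (We only use $n\geq2$, so that no confusion with $u_1^s$ arises.)

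To distinguish solutions, we fix a smooth function $\vartheta:\re\to[0,1]$, equal to $1$ for $t\leq\tau_0/2$ and to $0$ for $t\geq\tau_0$, and we set
\[
\Theta(u):=\int_0^{\tau_0}\!\!\int_{|x|\leq2\tau_0}\vartheta''(t)\,u(t,x)\,dx\,dt.
\]
This functional is linear and continuous on $L^1_\loc$, and $\Theta(\bar u_n)=0$ by symmetry. The next estimate is uniform with respect to the depth of the perturbation.

\begin{prop}[A priori estimate]\label{prop:apriori}
There is $C_*\geq1$, independent of $n$ and $k$, with the following property. Let $s$ and $s'$ be $n$-admissible, let $1\leq k\leq n$ be such that $s_j=s_j'$ for $j>k$, and let $v:=u_n^s-u_n^{s'}$. Then
\[
|s_k-s_k'|+\|v\|_{L^\infty([0,\tau_0]\times\re^3)}\leq C_*\Big(|\Theta(v)|+\max_{j<k}|s_j-s_j'|\Big).
\]
\end{prop}

\begin{proof}
Set $d_j:=|s_j-s_j'|$, $d_0:=0$, and $S:=\max_{j<k}d_j$. We have $\Box v+Vv=0$, where $V$ is the average of $f'$ between the two solutions. Thus $v=\G g$, where $g$ is the measure $\delta_{\{t=0\}}\otimes v_t(0)-Vv$. Let $g_j$ be its restriction to $\mathcal R_j:=[0,\tau_j]\times\{|x|\leq8\tau_j\}$, and let
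\[
q_j:=\Gamma_j\left|\int\vartheta\,dg_j\right|,\qquad\mu_j:=\Gamma_j\|g_j\|.
\]
Then $q_0=|\Theta(v)|$ and $g_{k+1}=0$. Note that $\vartheta=1$ on $\mathcal R_j$ for $j\geq1$.

\parag{Splitting at one scale}
Let $j\leq k$. By finite speed of propagation, in $\mathcal R_j$ we have $v=v_j'+v_j''$, where $v_j'$ is supported in $\{|x|\leq2\tau_j\}$ and $v_j''$ in $\{4\tau_j\leq|x|\leq7\tau_j\}$.

In the annulus $\bar u_n=0$, so that $0\leq V\leq p$. By~(\ref{est:basic}),
\[
\|v_j''(t)\|_1\leq2td_j/\Gamma_j,\qquad\|v_j''(t)\|_\infty\leq C\tau_j^{-2}d_j/\Gamma_j.
\]
Hence the part of $g_j$ in the annulus has total variation at most $2d_j/\Gamma_j$, and integral at least $d_j/(2\Gamma_j)$ in absolute value.

The remaining part of $g_j$ is $\tilde g=g_{j+1}-\one_{[\tau_{j+1},\tau_j]}Vv_j'$, and $v_j'=\G\tilde g$. In $\mathcal R_j\cap\{t\geq\tau_{j+1}\}$ both solutions differ from $B_j$ by at most $4$, by~(\ref{est:ubar1}), and so $|V-f'(B_j)|\leq C(1+|B_j|^{p-2})$. By H\"older's inequality and~(\ref{est:Bj-int}),
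\[
C\int_0^{\tau_j}t\left(1+\|B_j(t)\|_\infty^{p-2}\right)dt\leq Cm_j\tau_j^\alpha\leq m_j^{-\delta}.
\]
The values of $V$ outside the support of $v_j'$ play no role, and the integral in~(\ref{hp:V}) is scale-invariant. Therefore Proposition~\ref{prop:gain} applies after rescaling by $\ell_j$, with $t_0=\tau_{j+1}/\ell_j$ and $t_1=\tau_j/\ell_j$.

\parag{Estimate of the total variations}
Since $\Gamma_jG_j=2\Gamma_{j+1}$, for $0\leq j<k$ we obtain
\[
2q_{j+1}\leq q_j+2d_j+\frac{\mu_{j+1}}{50},\qquad\mu_j\leq2q_{j+1}+2d_j+\frac{\mu_{j+1}}{50},
\]
while $d_k/2\leq q_k\leq\mu_k\leq2d_k$. Let $q$ and $\mu$ be the maxima of $q_j$ and $\mu_j$ for $0\leq j\leq k$. Then $q\leq q_0+2S+\mu/50$ and $\mu\leq4q+2S+\mu/50$. Hence
\begin{equation}
d_k/2\leq\mu\leq12(q_0+S).
\label{est:mu}
\end{equation}

\parag{Uniform estimate}
Set
\[
X_j:=\sup_{\mathcal R_j}\left(|v|+|Vv|\right)+\sup_{|x|\leq8\tau_j}|v_t(0)|,\qquad Y_j:=\sup_{t\leq\tau_j}\|\nabla v_j'(t)\|_2.
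\]
We have $\|v_j'(t)\|_1\leq\mu/\Gamma_j$, and $V\leq\ell_j^{-O(1)}$ in $\mathcal R_j\cap\{t\geq\tau_{j+1}\}$. The energy estimate and Nash's inequality $\|w\|_2\leq C\|w\|_1^{2/5}\|\nabla w\|_2^{3/5}$ give
\[
Y_j\leq CX_{j+1}+\ell_j^{-O(1)}(\mu/\Gamma_j)^{2/5}Y_j^{3/5},
\]
so that $Y_j\leq CX_{j+1}+\ell_j^{-O(1)}\mu/\Gamma_j$. From~(\ref{est:trace}) we obtain $|v_j'|\leq CX_{j+1}+\ell_j^{-O(1)}Y_j$. Adding the contribution of the annulus, we find
\[
X_j\leq\ell_j^{-O(1)}\left(X_{j+1}+(\mu+S)/\Gamma_j\right).
\]
Since $X_{k+1}=0$ and $\ell_0\cdots\ell_j\geq\ell_j^2$, it follows that
\[
X_0\leq(\mu+S)\sum_{j\geq0}\ell_j^{-O(1)}/\Gamma_j.
\]
The series converges because $N$ is large, and we conclude by~(\ref{est:mu}).
\end{proof}

We fix $\gamma_0>0$ such that $C_*(2+4C_*)\gamma_0\leq1/2$. For $|\gamma|\leq\gamma_0$, let $\mathcal S_\gamma$ be the set of finitely supported sequences $s$ with $\|s\|_\infty\leq4C_*\gamma_0$ such that, along some sequence $n\to+\infty$,
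\[
s\text{ is $n$-admissible}\qquad\text{and}\qquad\Theta(u_n^s)\to\gamma.
\]
In particular $0\in\mathcal S_0$. We denote by $\mathbf e_k$ the $k$-th unit sequence.

\begin{lemma}[Steering from arbitrarily small scales]\label{lemma:steer}
Let $|\gamma|,|\gamma'|\leq\gamma_0$, let $s\in\mathcal S_\gamma$, and let $k$ be larger than every index in the support of $s$. Then $s+\theta\mathbf e_k\in\mathcal S_{\gamma'}$ for some $\theta\in\re$.
\end{lemma}

\begin{proof}
Take $n\geq k$ in the sequence associated with $s$, so large that $|\Theta(u_n^s)|<2\gamma_0$. Write $w_\theta:=u_n^{s+\theta\mathbf e_k}$. Let $I_n$ be the set of those $\theta$ for which $s+\theta\mathbf e_k$ is $n$-admissible and $|\Theta(w_\theta)|\leq2\gamma_0$.

By Proposition~\ref{prop:apriori}, the map $\theta\mapsto\Theta(w_\theta)$ is injective on $I_n$, and $|\theta|\leq4C_*\gamma_0$ on $I_n$. The same proposition with $s'=0$ then gives $|w_\theta-\bar u_n|\leq1/2$ for $\theta\in I_n$.

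A difference $w_{\theta'}-w_\theta$ is supported in $\{t+|x|\geq5\tau_k\}$, where $|\bar u_n|\leq3\ell_k^{-1}$. By~(\ref{est:basic}) and Gronwall's lemma there is $L_k$, \emph{independent of $n$}, with this property: if $\theta\in I_n$ and $L_k|\theta'-\theta|\leq1/4$, then $s+\theta'\mathbf e_k$ is $n$-admissible and
\begin{equation}
|w_{\theta'}-w_\theta|\leq L_k|\theta'-\theta|.
\label{est:lip}
\end{equation}
Hence $I_n$ is compact, and its points with $|\Theta(w_\theta)|<2\gamma_0$ are interior. The component of $0$ is a nondegenerate interval, and by injectivity the values at its endpoints are $-2\gamma_0$ and $2\gamma_0$. So $\Theta(w_{\theta_n})=\gamma'$ for some $\theta_n\in I_n$. By~(\ref{est:lip}), any limit point $\theta$ of $\{\theta_n\}$ has the required property.
\end{proof}

\section{Passing to the limit}\label{sec:limit}

\subsection{Identification of the limit}

\begin{prop}[The limit is forced by symmetry]\label{prop:forced}
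Let $\{\A_k\}$ be a local scheme, and let $s\in\mathcal S_\gamma$. Then $\Theta(\A_k(u_0,u_1^s))\to\gamma$.
\end{prop}

\begin{proof}
By consistency, it is enough to show that $\Theta(w)=\gamma$ for every limit point $w$ of $\{\A_k(u_0,u_1^s)\}$. Let $c$ be the speed of the scheme. We fix $j_0$ larger than every index in the support of $s$, and such that $c\tau_{j_0}\leq1$. For $n\geq j_0$ in the sequence associated with $s$, we apply Proposition~\ref{prop:ws} on $[0,\tau_0]$ to $u:=u_n^s$ and $v:=w-u$.

\begin{itemize}
\item Step~1. The scheme applied to the datum of $u$ converges to $u$ on $[0,\tau_0]$, by consistency and the last statement of Proposition~\ref{prop:ws}. The data of $u$ and $w$ agree for $|x|>R\ell_{n+1}$. By locality, $v$ vanishes for $|x|>R\ell_{n+1}+ct$.

\item Step~2. Let $j_0\leq j\leq n$. In the ball $\{|x|<10\tau_j\}$ we have $u_1^s=0$, and $u_0$ is $m_j$-odd. By symmetry and locality, $w$ is $m_j$-odd in the cone $\{|x|+ct<10\tau_j\}$. In this cone $u$ coincides with $\bar u_n$, and is $m_j$-odd as well. For $t\leq\tau_j^2$, Step~1 shows that $v(t)$ is supported in $\{|x|\leq2\tau_j\}$, hence inside the cone. Therefore $v(t)$ is $m_j$-odd in the whole space.

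\item Step~3. Let $t\in[\tau_{j+1}^2,\tau_j^2]$ if $j_0\leq j<n$, and $t\in[0,\tau_n^2]$ if $j=n$. By~(\ref{est:ubar1}) we have $|u|\leq|B_j|+3$ on the support of $v(t)$. Then~(\ref{est:wirt}) gives
\[
\|f'(u)v\|_2\leq\lambda_j(t)\|\nabla v\|_2,
\]
with $\lambda_j$ as in~(\ref{defn:lambda}). For $t\geq\tau_{j_0}^2$ we have $|u|\leq4\ell_{j_0}^{-1}$ by~(\ref{est:ubar2}). Since $\sum m_j^{-\delta}$ converges, the assumption of Proposition~\ref{prop:ws} holds with $\Lambda$ independent of $n$.

\item Step~4. We have $|u|\leq4\ell_n^{-1}$, and by~(\ref{est:cut}) the datum of $u$ has norm at most $\ell_n^{-O(1)}$ in $H^3\times H^2$. By~(\ref{est:reg}) we can take $L=\ell_n^{-O(1)}$. By~(\ref{est:Dj}) we can take $e_0=C\tau_{n+1}=C\ell_n^{\kappa Q}$. Since $Q$ is large, $L^pe_0^\nu\to0$ as $n\to+\infty$.
\end{itemize}
Proposition~\ref{prop:ws} now shows that $u_n^s\to w$ in $L^2((0,\tau_0)\times\re^3)$ along our sequence. Hence $\Theta(w)=\gamma$.
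\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

Let $\mathcal K_\gamma:=\{(u_0,u_1^s):s\in\mathcal S_\gamma\}$, and let $\mathcal K$ be the closure in $\X\times\X$ of the union of these sets for $|\gamma|\leq\gamma_0$. The map $s\mapsto u_1^s$ is continuous on $\{\|s\|_\infty\leq1\}$ with the product topology, so $\mathcal K$ is compact. Letting $k\to+\infty$ in Lemma~\ref{lemma:steer}, we see that \emph{each} $\mathcal K_\gamma$ is dense in $\mathcal K$.

Given a local scheme, a rational $\gamma\in[-\gamma_0,\gamma_0]$, and an integer $i\geq1$, consider the set
\[
\left\{D\in\mathcal K:\ |\Theta(\A_k(D))-\gamma|<1/i\ \text{ for some }k\geq i\right\}.
\]
It is open by the continuity of the scheme. It is dense because it contains $\mathcal K_\gamma$, by Proposition~\ref{prop:forced}. By Baire's theorem, the intersection of these sets is a dense $G_\delta$ subset of $\mathcal K$.

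For $D$ in this intersection, every $\gamma\in[-\gamma_0,\gamma_0]$ is a cluster value of $\{\Theta(\A_k(D))\}$. By consistency, for every such $\gamma$ the sequence $\{\A_k(D)\}$ has a limit point $w$ with $\Theta(w)=\gamma$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

By Proposition~\ref{prop:local}, the previous proof applies to the minimizers in $\re^3$. It provides an oscillating datum $D\in\mathcal K$, whose limit points are distinguished by their restrictions to $[0,\tau_0]\times\{|x|\leq2\tau_0\}$. This datum has the form $(u_0,u_1^s)$ with $\|s\|_\infty\leq1$. As observed in Section~\ref{sec:cascade}, it has the required regularity, and its norms and the size of its support tend to $0$ as $m_0\to+\infty$. This proves statement~(2).

Now let $d\geq3$, and write $x=(x',x'')\in\re^3\times\re^{d-3}$. Data that vanish near the origin are dense in $\X\times\X$, so it is enough to approximate one such datum $D_*$. Let $\xi\in C_c^\infty(\re^{d-3})$ be equal to $1$ near the origin, with $\xi:=1$ if $d=3$. As $m_0\to+\infty$, the datum
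\[
D_*(x)+\xi(x'')D(x')
\]
tends to $D_*$. For large $m_0$ it coincides with $D(x')$ in $\{|x|<10\tau_0\}$. By Proposition~\ref{prop:local}, the difference between its minimizers and the three-dimensional minimizers for $D$ tends to $0$ in $L^1([0,\tau_0]\times\{|x|\leq5\tau_0\})$. In view of Theorem~\ref{thm:ST}, it is an oscillating datum. This proves statement~(1). \qed

\section{Open problems}\label{sec:open}

Two cases of De Giorgi's question are not decided by our results.

\begin{open}[Smooth data]
Does the whole family $\{u_\ep\}$ converge when $u_0$ and $u_1$ are smooth and compactly supported?
\end{open}

By~\cite{Struwe}, convergence can fail only after the smooth solution has ceased to exist. A counterexample along the lines of this paper would need a singularity that creates an unstable cascade dynamically.

\begin{open}[Small supercritical exponents]
Does statement~(1) of Theorem~\ref{thm:main} hold when $d\geq4$ and $(d+2)/(d-2)<p\leq5$?
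\end{open}

Proposition~\ref{prop:local} holds for all $d$ and $p$. Our amplifier, on the contrary, uses the positivity of Kirchhoff's kernel, and the fact that the decay rate $1/2$ of a layer exceeds the scaling exponent $\alpha$.

\end{document}
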